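# Reversible motions of positive probability in rarefied systems of potentially interacting particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N\ge2$ particles on a torus of dimension $d\ge2$, interacting through a smooth potential of finite range with a regular repulsive edge. We prove that, for every such potential and every positive energy, the system is non-ergodic at all sufficiently low densities. With probability at least a power of the density, the motion is quasi-periodic and two interacting subsystems keep their relative velocity for all time. For hard disks this probability is zero. No genericity assumption is made: near the edge of the potential the averaged field of forces is always that of the periodic Toda lattice. Consequences for the momentum and entropy of a subsystem are derived.

## *Introduction.*

Newton's equations do not distinguish past from future, while thermodynamics predicts that two interpenetrating streams of gas lose their relative velocity. The usual reconciliation is that motions which fail to relax are exceptional. This has been proved for hard bodies. Real particles interact through smooth potentials, so one must ask whether the same is true for them.

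Somsikov [14] approached irreversibility by dividing a gas into subsystems and following the force between them. He distinguished irreversible motions, in which this force decays, from reversible, cyclic ones. He argued for the decay of the force for hard disks, and transferred the conclusion to rarefied potential systems by letting the range of interaction tend to zero. The measure and stability of the cyclic motions were left open.

For hard balls on a torus, the programme begun by Sinai [13] was completed by Simányi [12]: the flow is mixing for every $N$. For smooth potentials, Donnay [4, 5] found stable orbits in certain two-particle systems. Turaev and Rom-Kedar [15] obtained stable orbits near tangent orbits of planar billiards, and islands of ballistic motion have been seen numerically in soft Lorentz gases [8].

The closest work for general $N$ is that of Rom-Kedar and Turaev [11]. They prove non-ergodicity in a container at high energy, for generic interactions or under non-degeneracy assumptions on an averaged potential. Their particles move synchronously and stay away from collisions. This does not cover a rarefied gas of finite range, where the averaged potential vanishes identically near such configurations. They also note that the mechanism of grazing collisions had not been carried beyond two particles. Derivations of the Boltzmann equation [2, 3] concern limited time intervals and do not decide the question.

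Here we treat any number of particles, in any dimension, with a given potential from an explicit class. The result holds at every positive energy and at every sufficiently low density. It comes with a lower bound for the probability of reversible motion, and all interactions in these motions are grazing.

The main idea is to choose a family of lattice planes whose period is slightly less than $N$ ranges of interaction. The particles move in $N$ equally spaced parallel layers, and each is held in its layer by weak encounters with its two neighbours. Averaging a potential along a lattice plane is Lindhard's idea from the theory of channeling [9]. Averaging over fast parallel motion, followed by KAM theory for a chain of oscillators, is used in [11]. The new elements are the choice of the planes according to the density and the universal Toda limit, which removes the non-degeneracy assumptions.

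We first define the model and recall the hard-disk case. We then compute the field of forces between the layers and construct invariant tori on a given energy surface. Finally we apply the construction to rarefied systems and to the entropy of a subsystem.

## *Mathematical apparatus.*

The masses and the range of interaction are equal to one. On the torus $\mathbb R^d/\mathcal L$, where $\mathcal L$ is a lattice, the Hamiltonian is

$$
H=\frac12\sum_{j=1}^N|p_j|^2+V,\qquad V=\sum_{i<j}\sum_{\lambda\in\mathcal L}\Phi(|q_i-q_j+\lambda|).
$$

We remove the trivial integrals by setting $\sum p_j=0$ and using the canonical coordinates $Q_j=q_j-q_N$, $p_j$, $j<N$. There remain $n=d(N-1)$ degrees of freedom. Let $\mu$ be the normalized microcanonical measure on the surface $H=E>0$.

The function $\Phi$ is smooth on $(0,\infty)$, is bounded below, and vanishes on $[1,\infty)$. At the origin, $\Phi(|q|)$ is either smooth or tends to $+\infty$. Put

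$$
u(s)=\Phi(1-s),\qquad \sigma(s)=u(s)/u'(s).
$$

We call $\Phi$ *admissible* if $u,u'>0$ for small $s>0$ and

$$
\sigma(s)^k\,u^{(k)}(s)/u(s)\to1\quad\text{as } s\downarrow0,\quad\text{for every } k. \tag{1}
$$

Only the edge of the potential enters this condition. It holds whenever the smooth function $u$ is positive for small $s>0$ and is given there by a finite formula in algebraic operations, exponentials and logarithms. Examples are $\Phi=e^{-1/(1-r^2)}$ and $\Phi=r^{-12}e^{-1/(1-r)}$ for $r<1$.

To see this, recall that functions given by such formulas have limits, finite or infinite [6]. Since $u$ is flat at $0$, we must have $su'/u\to\infty$, that is, $\sigma/s\to0$. L'Hôpital's rule gives $\sigma'=1-uu''/u'^2\to0$. The same argument applies to $u',u'',\dots$, and (1) follows.

Our main result is the following.

**Theorem 1.** *Let $\Phi$ be admissible, $d\ge2$, $N\ge2$ and $E>0$. There are $L_0=L_0(\Phi,N,d,E)$ and $\kappa=\kappa(N,d)$ with the following property. Let $\mathcal L=L\mathbb Z^d$ with $L\ge L_0$. Let $w_1,\dots,w_N$ be any vectors in a common hyperplane through the origin, with*

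$$
\sum w_j=0,\qquad \tfrac12\sum|w_j|^2=E. \tag{2}
$$

*Then the surface $H=E$ contains a compact invariant set $\mathcal K$, consisting of $n$-dimensional tori with quasi-periodic motion, such that*

$$
\mu(\mathcal K)\ge L^{-\kappa},\qquad |p_j(t)-w_j|\le L^{-1/4}\quad\text{on }\mathcal K\text{ for all } j,\ t.
$$

*On every orbit in $\mathcal K$, each particle interacts with its cyclic neighbours at arbitrarily large times.*

Reversing the velocities maps $\mathcal K$ to a disjoint invariant set of the same measure. In particular, the flow is not ergodic.

The proof uses two published results. We write $\mathbb T=\mathbb R/\mathbb Z$.

**(A) The Toda lattice** ([7], Theorems 1.1 and 1.2). For every $N\ge2$, the Hamiltonian

$$
H_T=\frac12\sum_{j=1}^N\eta_j^2+\sum_{j=1}^Ne^{-(Y_{j+1}-Y_j)},\qquad Y_{N+1}=Y_1,\quad Y_N=0,\quad\sum\eta_j=0,
$$

has analytic action-angle variables $(\psi,I)\in\mathbb T^{N-1}\times(0,\infty)^{N-1}$ on an open dense set. In these variables $H_T=h(I)$, and the Hessian of $h$ is positive definite.

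We fix a ball $D$ such that $\nabla h$ has a smooth inverse $I(\cdot)$ near $\overline D$. From now on $(Y,\eta)$ stays in a fixed compact neighbourhood of the corresponding tori.

**(B) The KAM theorem with parameters** ([1], Theorem B; the analytic version is in [10]). Fix $l=4n+4$ and $0<\gamma<1$. For a bounded convex open set $\mathcal O\subset\mathbb R^n$, let $\mathcal O_\gamma$ consist of the points $\alpha\in\mathcal O$ at distance at least $\gamma$ from the boundary such that

$$
|k\cdot\alpha|\ge\gamma|k|^{-n}\quad\text{for all }k\in\mathbb Z^n\setminus\{0\}.
$$

There is $\varepsilon=\varepsilon(n,\gamma)>0$, independent of $\mathcal O$, with the following property. Consider the Hamiltonians

$$
e(\alpha)+\alpha\cdot X+P(\vartheta,X,\alpha),\qquad \vartheta\in\mathbb T^n,\ |X|\le1,\ \alpha\in\mathcal O,\qquad \|P\|_{C^l}\le\varepsilon .
$$

Then there are maps $\varphi:\mathcal O_\gamma\to\mathcal O$ and $g:\mathbb T^n\times\mathcal O_\gamma\to\{|X|\le1\}$ such that:

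- $\varphi-\mathrm{id}$ and $g$ have Lipschitz constants at most $1/2$;
- the graph $X=g(\vartheta,\alpha)$ is invariant for the Hamiltonian with parameter $\varphi(\alpha)$;
- the flow on this graph is conjugate, by a map close to the identity, to the linear flow with frequency $\alpha$.

Averaging $\dot\vartheta=\varphi(\alpha)+\partial_XP$ over time shows that we may also assume $|\varphi(\alpha)-\alpha|\le1$.

Below, constants $c,C>0$ may depend on $\Phi,N,d,E$ and on the order of differentiation. Exponents denoted by $\kappa$ depend only on $N$ and $d$. All of them may change from line to line.

## *Irreversible dynamics.*

Select a subsystem of $N_1$ particles, $1\le N_1<N$, and let $\Upsilon$ be its total momentum. Then $\dot\Upsilon$ is the generalized force of [14].

For hard balls the reduced flow is mixing [12], and the equilibrium mean of $\Upsilon$ is zero. Hence the mean of $\Upsilon(t)$ tends to zero for every absolutely continuous initial distribution. The time average $\overline\Upsilon$ vanishes almost surely, and periodic and quasi-periodic motions have probability zero. These known facts will serve for comparison.

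## *The field of forces between layers.*

Consider a lattice which, in suitable orthonormal coordinates $(x,y)\in\mathbb R^{d-1}\times\mathbb R$, has the form

$$
\mathcal L=(G\mathbb Z^{d-1}\times\{0\})\oplus\mathbb Z\,(a,Nb),\qquad b=1-\delta. \tag{3}
$$

Here $G$ is a matrix, $a\in\mathbb R^{d-1}$ is arbitrary, and $\delta>0$ is small. Write $\sigma=\sigma(\delta)$. We assume that for some number $\Lambda$

$$
\|G^{-1}\|\le1,\qquad\|G\|\le\Lambda,\qquad\sigma^{-1}\le\Lambda,\qquad u(\delta)\le\Lambda^{-K}. \tag{4}
$$

The exponent $K=K(N,d)$ will be chosen large. The symbol $o(1)$ refers to $\delta\to0$, uniformly in the other data.

**Lemma 1.** *As $\delta\to0$, we have $\sigma=o(\delta)$ and $\log\sigma=o(|\log u(\delta)|)$. For each $k$,*

$$
\sigma^ku^{(k)}(\delta-\sigma t)/u(\delta)\to e^{-t} \tag{5}
$$

*locally uniformly in $t$. Given $t_0$ and $M$, for small $\delta$ the left side is bounded by $C(1+|t|)^{-M}$ for all $t\ge-t_0$.*

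*Proof.* By (1), $\sigma'(s)\to0$, so $\sigma(s)$ has a limit at $0$. This limit is zero, since otherwise $\log u$ would be bounded. Thus $\sigma=o(\delta)$. Integrating $(\log\sigma)'=\sigma'\cdot(\log u)'$ gives the second assertion.

Let $\epsilon=\sup_{s\le2\delta}|\sigma'(s)|$, so that $\epsilon=o(1)$. For $-t_0\le t<\delta/\sigma$ we have $|\sigma(\delta-\sigma t)/\sigma-1|\le\epsilon|t|$. By (1), uniformly on this interval,

$$
\frac{d}{dt}\log u^{(k)}(\delta-\sigma t)=-(1+o(1))\frac{\sigma}{\sigma(\delta-\sigma t)}.
$$

The left side of (5) tends to $1$ at $t=0$. Integration gives (5), and also the bound $2(1+\epsilon t)^{-1/(2\epsilon)}$ for $t\ge0$. For $t\ge\delta/\sigma$ the function vanishes. ∎

In particular, (4) forces $\Lambda\to\infty$ as $\delta\to0$.

Place the particles at

$$
q_j=(G\theta_j,\ jb+\sigma Y_j),\qquad\theta_j\in\mathbb T^{d-1},\qquad\theta_N=0,\quad Y_N=0 .
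$$

For bounded $Y$ and small $\delta$, this is an injective chart of the reduced configuration space. Put $\theta_{N+1}=\theta_1+G^{-1}a$ and $Y_{N+1}=Y_1$. Non-adjacent layers are at distance at least $2b-O(\sigma)>1$ and do not interact. Therefore

$$
V=\sum_{j=1}^NW(\theta_{j+1}-\theta_j,\,Y_{j+1}-Y_j),
$$

$$
W(\theta,z)=\sum_{k\in\mathbb Z^{d-1}}\Phi\Big(\sqrt{|G(\theta+k)|^2+(b+\sigma z)^2}\Big).
$$

For $N=2$, the two terms of $V$ correspond to two different images of the same pair.

Let $\overline W(z)$ be the mean of $W$ over $\theta$, and define

$$
\omega^2=(2\pi\sigma)^{(d-1)/2}\,u(\delta)/|\det G| .
$$

By (4), for small $\delta$,

$$
\Lambda^{-2d}u(\delta)\le\omega^2\le u(\delta)\le\Lambda^{-K}. \tag{6}
$$

**Lemma 2.** *For $z$ in any fixed compact interval and every $k$,*

$$
\|\omega^{-2}\overline W-e^{-z}\|_{C^k}=o(1),\qquad\|W\|_{C^k}\le C\omega^2\Lambda^{2k+2d}.
$$

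*Proof.* Unfold the sum and substitute $G\theta=\sqrt\sigma\,\zeta$. This gives

$$
\omega^{-2}\overline W(z)=(2\pi)^{-(d-1)/2}\int_{\mathbb R^{d-1}}\frac{u(\delta-\sigma t)}{u(\delta)}\,d\zeta,
$$

where

$$
t=z+\frac{|\zeta|^2}{R+b+\sigma z},\qquad R=\sqrt{\sigma|\zeta|^2+(b+\sigma z)^2}=b+\sigma t .
$$

Locally uniformly, $t\to z+|\zeta|^2/2$ and $\partial_zt\to1$. On the support of the integrand, $1/2\le R\le1$. Hence on this support

$$
t\ge z+|\zeta|^2/2,\qquad \partial_z^it=O(\sigma^{i-1})\quad(i\ge1).
$$

By Lemma 1, each $z$-derivative of the integrand converges to the corresponding derivative of $e^{-z-|\zeta|^2/2}$, with an integrable majorant independent of $z$. This proves the first assertion.

At each point only boundedly many terms of $W$ are non-zero. By Lemma 1, $|\Phi^{(i)}|\le Cu(\delta)\sigma^{-i}$ at the distances which occur. Each derivative of $W$ therefore costs at most a factor $C\|G\|/\sigma\le C\Lambda^2$. Together with (6), this proves the second assertion. ∎

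The averaged force is thus exponential, whatever the admissible potential. To justify the averaging, we need non-resonant velocities along the layers.

**Lemma 3.** *Let $w_j\in\mathbb R^{d-1}$ satisfy (2). For large $\Lambda$ there are $v_j\in\mathbb R^{d-1}$ satisfying (2), with $|v_j-w_j|\le C/\Lambda$, such that the vectors $c_j=G^{-1}(v_{j+1}-v_j)$, where $v_{N+1}=v_1$, obey*

$$
|k\cdot c_j|\ge\Lambda^{-3}|k|^{-d}\quad\text{for all } k\in\mathbb Z^{d-1}\setminus\{0\}.
$$

*Proof.* In the space $\sum v_j=0$, take the ball of radius $1/\Lambda$ about $w$. The functional $v\mapsto k\cdot c_j$ has norm at least $1/\Lambda$. So the inequality $|k\cdot c_j|<2\Lambda^{-3}|k|^{-d}$ holds on at most a fraction $C\Lambda^{-1}|k|^{-d}$ of the ball.

The sum of these fractions over $j$ and $k$ is $O(1/\Lambda)$. Choose a point outside all these sets, and multiply it by a factor $1+O(1/\Lambda)$ to restore the energy. ∎

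Solve the equations $c_j\cdot\partial_\theta U_j=\overline W-W$ by Fourier series in $\theta$. Lemma 3 gives $\|U_j\|_{C^k}\le C\Lambda^3\|W\|_{C^{k+2d}}$. Put

$$
\chi=\sum_{j=1}^NU_j(\theta_{j+1}-\theta_j,\,Y_{j+1}-Y_j).
$$

Regard $\chi$ as a translation-invariant function of $q_1,\dots,q_N$, with gradients $\nabla_j\chi$. By construction and Lemma 2,

$$
\sum_j(v_j,0)\cdot\nabla_j\chi=\sum_j\overline W(Y_{j+1}-Y_j)-V,\qquad\|\nabla_j\chi\|_{C^l}\le\omega^2\Lambda^\kappa, \tag{7}
$$

where the norm is taken in $(\theta,Y)$.

Introduce new momenta $J_j\in\mathbb R^{d-1}$ and $\eta_j\in\mathbb R$, with $\sum J_j=0$ and $\sum\eta_j=0$, by

$$
p_j=(v_j,0)+\omega\,(\sigma G^{-\top}J_j,\ \eta_j)+\nabla_j\chi . \tag{8}
$$

The independent variables are those with $j<N$. The form $\sum_{j<N}p_j\cdot dQ_j$ differs from $\sigma\omega(J\cdot d\theta+\eta\cdot dY)$ by a closed form. Hence, after a constant rescaling of time, the motion has the Hamiltonian $\mathcal H=\omega^{-2}(H-E)$ in the canonical variables $(\theta,J,Y,\eta)$.

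Define a symmetric matrix $B$, a vector $\nu$ and a norm $\|\cdot\|_*$ by

$$
\langle BJ,J\rangle=\sigma^2\sum_{j=1}^N|G^{-\top}J_j|^2,\qquad
\nu=B\Big(\frac{G^\top v_j}{\sigma\omega}\Big)_{j<N},\qquad
\|\xi\|_*^2=\langle B^{-1}\xi,\xi\rangle .
$$

By (2) and (4), for small $\delta$,

$$
\Lambda^{-4}\le B\le1,\qquad|\xi|\le\|\xi\|_*\le\Lambda^2|\xi|,\qquad\|\nu\|_*=\sqrt{2E}/\omega . \tag{9}
$$

Substitute (8) into $H$ and use (7). The oscillating part of $V$ cancels, and we obtain

$$
\mathcal H=\tfrac12\|\nu+BJ\|_*^2-\tfrac12\|\nu\|_*^2+H_T(Y,\eta)+f_1+f_2, \tag{10}
$$

where

$$
f_1=\sum_j\big(\omega^{-2}\overline W(z)-e^{-z}\big)\big|_{z=Y_{j+1}-Y_j},
$$

$$
f_2=\omega^{-1}\sum_j(\sigma G^{-\top}J_j,\eta_j)\cdot\nabla_j\chi+\tfrac12\omega^{-2}\sum_j|\nabla_j\chi|^2 .
$$

On the region $|J|\le2\Lambda^8$, Lemma 2 and (7) give

$$
\|f_1\|_{C^l}=o(1),\qquad\|f_2\|_{C^l}\le\omega\Lambda^\kappa . \tag{11}
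$$

The term $f_1$ may be much larger than the eigenvalues of $B$, so a KAM theorem requiring uniform twist would not suffice. However, $f_1$ does not depend on $J$, and this allows us to use (B).

## *Reversible dynamics.*

**Theorem 2.** *There are $K=K(N,d)$ and $\delta_0=\delta_0(\Phi,N,d,E)>0$ with the following property. Suppose that $0<\delta<\delta_0$, that (3) and (4) hold, and that $w_j\in\mathbb R^{d-1}\times\{0\}$ satisfy (2). Then the surface $H=E$ contains a compact union $\mathcal K$ of invariant $n$-tori with quasi-periodic motion, such that*

$$
\mu(\mathcal K)\ge u(\delta)^n,\qquad|p_j-w_j|\le C/\Lambda\quad\text{on }\mathcal K .
$$

*On every orbit in $\mathcal K$, each particle interacts with its cyclic neighbours at arbitrarily large times.*

*Proof.* We choose the constants in the order $\gamma$, $\rho$, $K$, $\delta_0$.

*Choice of frequencies.* Write $\alpha=(\alpha',\alpha'')$, where $\alpha'$ corresponds to the angles $\theta$ and $\alpha''$ to the Toda angles $\psi$. Set

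$$
\mathcal O=\{|\alpha'-\nu|<\Lambda^4\}\times D,\qquad\alpha^0=(\nu,\ \text{centre of }D).
$$

Let $c_0$ be one quarter of the smaller of $1$ and the radius of $D$. Let $\mathcal D$ be the compact set of $\alpha$ with $|\alpha-\alpha^0|\le c_0$ and $|k\cdot\alpha|\ge2\gamma|k|^{-n}$ for all $k\neq0$.

Each $k$ removes from this ball a volume at most $C\gamma|k|^{-n-1}$, wherever the ball is situated. We can therefore fix $\gamma\le c_0$, depending only on $N$ and $d$, so that $\mathcal D$ fills at least half of the ball.

*Construction of the tori.* Put $\vartheta=(\theta,\psi)$, $Z=(J,I)$ and

$$
Z(\alpha)=\big(B^{-1}(\alpha'-\nu),\ I(\alpha'')\big).
$$

Substitute $Z=Z(\alpha)+\rho X$ with $|X|\le1$ and $\rho$ small. By (9), this keeps $|J|\le2\Lambda^8$. In the variables $(\vartheta,X)$, the Hamiltonian is

$$
\rho^{-1}\mathcal H=e(\alpha)+\alpha\cdot X+P,
$$

where

$$
P=\frac\rho2\langle BX',X'\rangle+\frac{h(I(\alpha'')+\rho X'')-h(I(\alpha''))-\rho\,\alpha''\cdot X''}{\rho}+\frac{f_1+f_2}{\rho}.
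$$

Only $f_2$ depends on $\alpha'$, and each derivative in $\alpha'$ costs at most $\Lambda^4$. By (11),

$$
\|P\|_{C^l}\le C\rho+C\rho^{-1}\big(o(1)+\omega\Lambda^{\kappa+4l}\big).
$$

Take $\rho$ small, then $K$ large in (6), then $\delta_0$ small. We get $\|P\|_{C^l}\le\varepsilon$. By (B), for each $\alpha\in\mathcal O_\gamma$ there is an invariant torus

$$
\mathcal T_\alpha=\{Z=Z(\varphi(\alpha))+\rho\,g(\vartheta,\alpha)\}.
$$

The inverse of $\alpha\mapsto Z(\alpha)$ is $(J,I)\mapsto(\nu+BJ,\nabla h(I))$. Its Lipschitz constant is bounded independently of $\delta$, because $B\le1$. For points $(\vartheta,Z)\in\mathcal T_\alpha$ and $(\tilde\vartheta,\tilde Z)\in\mathcal T_{\tilde\alpha}$, it follows that

$$
|\alpha-\tilde\alpha|\le2|\varphi(\alpha)-\varphi(\tilde\alpha)|\le C|Z-\tilde Z|+C\rho\big(|\alpha-\tilde\alpha|+|\vartheta-\tilde\vartheta|\big).
$$

We may assume that $C\rho\le1/2$. Then the tori are disjoint, and $\alpha$ is a Lipschitz function on their union, with a constant independent of $\delta$. We also have

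$$
|\nu+BJ-\alpha'|\le2\quad\text{on }\mathcal T_\alpha . \tag{12}
$$

*Fixing the energy.* Every orbit on $\mathcal T_\alpha$ is dense in it, so $\mathcal H$ has a constant value $\mathcal E(\alpha)$ there. This value is continuous in $\alpha$.

Put $\beta=\omega\Lambda^3$ and

$$
\mathcal R=\{s\alpha:\ \alpha\in\mathcal D,\ |s-1|\le\beta\}.
$$

For these points, $|s\alpha'-\nu|\le C\Lambda^3$, and $s\alpha''$ lies within $2c_0$ of the centre of $D$. Since $s\ge1/2$, the Diophantine condition holds with constant $\gamma$. Thus $\mathcal R\subset\mathcal O_\gamma$.

For $\alpha\in\mathcal D$ and $s=1\pm\beta$, relations (9) and (12) give, on $\mathcal T_{s\alpha}$,

$$
\|\nu+BJ\|_*-\|\nu\|_*=\pm\sqrt{2E}\,\Lambda^3+O(\Lambda^2).
$$

In (10) the terms $H_T+f_1+f_2$ are bounded, while $\|\nu\|_*\to\infty$. Hence $\mathcal E(s\alpha)$ has opposite signs at $s=1-\beta$ and $s=1+\beta$. Every ray through $\mathcal D$ therefore meets the compact set $\mathcal Z=\{\alpha\in\mathcal R:\mathcal E(\alpha)=0\}$. Define

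$$
\mathcal K=\bigcup_{\alpha\in\mathcal Z}\mathcal T_\alpha\subset\{H=E\}.
$$

*The measure of $\mathcal K$.* Let

$$
\pi(\alpha)=\frac{|\alpha^0|^2}{\alpha\cdot\alpha^0}\,\alpha
$$

be the central projection onto the hyperplane through $\alpha^0$ orthogonal to $\alpha^0$. By (6) and (9), $|\alpha^0|\gg\Lambda^4$ when $K$ is large. So $\mathcal R$ lies in the ball $|\alpha-\alpha^0|\le|\alpha^0|/2$, where $\pi$ has a bounded Lipschitz constant.

In the coordinates $\alpha=s\xi$, with $\xi$ in this hyperplane, the volume element is $|\alpha^0|s^{n-1}ds\,d\xi$. On $\mathcal D$ we have $|s-1|\le c_0/|\alpha^0|$. Since $\mathcal D$ has volume at least $c$, the set $\pi(\mathcal D)=\pi(\mathcal Z)$ has $(n-1)$-dimensional area at least $c$.

The map $(\vartheta,Z)\mapsto(\vartheta,\pi(\alpha))$ sends $\mathcal K$ onto $\mathbb T^n\times\pi(\mathcal D)$ with a bounded Lipschitz constant. Consequently the $(2n-1)$-dimensional Hausdorff measure of $\mathcal K$, in the variables $(\vartheta,Z)$, is at least $c$.

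On $\mathcal K$ we have $0<|\nabla\mathcal H|\le C/\omega$. The Liouville measure of $\mathcal K$ on the surface $\mathcal H=0$ is therefore at least $c\omega$. Now $dQ\,dp=(\sigma\omega)^n\,d\vartheta\,dZ$ and $H-E=\omega^2\mathcal H$. So in the original variables this measure is at least $c\,\sigma^n\omega^{n-1}$.

The whole energy surface has Liouville measure

$$
\mathrm{const}\int(E-V)_+^{n/2-1}\,dQ\le C|\det G|^{N-1},
$$

because $V$ is bounded below and $n\ge2$. By (4) and (6), for large $K$,

$$
\mu(\mathcal K)\ge u(\delta)^{(n-1)/2}\Lambda^{-\kappa}\ge u(\delta)^n .
$$

*Velocities and encounters.* By (7) and (8), $|p_j-(v_j,0)|\le\omega\Lambda^\kappa\le1/\Lambda$ on $\mathcal K$. Lemma 3 then gives the stated bound on $|p_j-w_j|$.

Since $\sigma=o(\delta)$ and $Y$ is bounded, adjacent layers are always at distance less than one. Each torus is a graph over all the angles, so it contains an open set on which particle $j+1$ lies almost directly above particle $j$. There the two particles exert a non-zero force on each other. By density, every orbit visits this set at arbitrarily large times. ∎

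## *Rarefied systems of potentially interacting particles.*

We now show that every sufficiently large cubic lattice has the form (3), with (4) satisfied.

*Proof of Theorem 1.* Take $\Lambda=L^3$, and define a small $\delta_*$ by $u(\delta_*)=L^{-3K-1}$. By Lemma 1, $\sigma(\delta_*)=L^{-o(1)}$ as $L\to\infty$. Let $\mathbf e$ be a unit normal to the hyperplane containing the $w_j$.

There is a primitive vector $k\in\mathbb Z^d$ with

$$
\Big|k-\frac{L\,\mathbf e}{N(1-\delta_*)}\Big|\le CL^{2/3}. \tag{13}
$$

Indeed, consider a square of $m^2$ integer points in $[-2L,2L]^2$, with $m=\lceil L^{2/3}\rceil$. The number of non-primitive points in it is at most

$$
\sum_{2\le i\le2L}(m/i+1)^2\le(\pi^2/6-1)m^2+O(m\log L+L)<m^2 .
$$

So we can make the first two coordinates of $k$ coprime, and round the others.

The lattice $L\mathbb Z^d$ lies in the planes $k\cdot q\in L\mathbb Z$ and meets each of them. Their spacing is $L/|k|$. Define $\delta$ by $L/|k|=N(1-\delta)$. By (13),

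$$
\delta=\delta_*+O(L^{-1/3})=\delta_*+o(\sigma(\delta_*)).
$$

Lemma 1 gives $\delta>0$, $u(\delta)\sim u(\delta_*)$ and $\sigma(\delta)\sim\sigma(\delta_*)$.

The lattice $L\mathbb Z^d\cap k^\perp$ has covolume $L^{d-1}|k|\le CL^d$, and its non-zero vectors have length at least $L$. For a reduced basis, the product of the lengths is at most $C$ times the covolume. The matrix $G$ of such a basis satisfies $\|G\|\le CL^2$ and, by Cramer's rule, $\|G^{-1}\|\le C/L$. Thus (3) and (4) hold for large $L$.

A rotation through an angle $O(L^{-1/3})$ takes the $w_j$ into $k^\perp$. Apply Theorem 2 to the rotated vectors. For large $L$, it gives

$$
|p_j-w_j|\le CL^{-1/3}\le L^{-1/4},\qquad\mu(\mathcal K)\ge L^{-n(3K+2)}.\qquad∎
$$

Theorem 2 also applies along sequences with $N\to\infty$.

**Corollary 1.** *Let $d=2$. For every $N\ge2$, $E>0$ and $\ell\ge1$, the flow is non-ergodic for all sufficiently small $\delta>0$ on both of the following tori:*

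1. *the square torus of side $L=N(1-\delta)$;*
2. *the rectangular torus with sides $\ell$ and $N(1-\delta)$.*

*Proof.* Take $a=0$, $G=L$ or $G=\ell$, and $\Lambda=\max(N,\ell,\sigma^{-1})$. By Lemma 1, (4) holds for small $\delta$. ∎

The first family contains sequences in the Boltzmann–Grad scaling, $N/L\to1$. The second contains thermodynamic limits in a strip, with density tending to $1/\ell$ and any prescribed energy per particle. In both cases $\delta$ depends on $N$.

## *Momentum and entropy of a subsystem.*

Return to the cubic torus and to the subsystem of $N_1$ particles. Choose a vector $\Upsilon_0$ with $|\Upsilon_0|^2=2EN_1(N-N_1)/N$. Put

$$
w_j=\Upsilon_0/N_1\ \text{ in the subsystem},\qquad w_j=-\Upsilon_0/(N-N_1)\ \text{ outside it}.
$$

These are two opposing streams whose relative motion carries all the energy. The vectors are collinear and satisfy (2), so Theorem 1 applies.

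**Corollary 2.** *For all sufficiently large $L$:*

1. *On $\mathcal K$, $|\Upsilon(t)-\Upsilon_0|\le NL^{-1/4}$ for all $t$.*
2. *The equilibrium autocorrelation satisfies*
$$
\lim_{t\to\infty}\frac1t\int_0^t\langle\Upsilon(0)\cdot\Upsilon(s)\rangle_\mu\,ds\ge\tfrac14|\Upsilon_0|^2L^{-\kappa}.
$$
3. *For any initial distribution supported on $\mathcal K$, the relative entropy of the subsystem's velocity distribution with respect to equilibrium is at least $\frac14\log L-C$ at all times.*

*Proof.* The first assertion follows by summing the bounds of Theorem 1. By the mean ergodic theorem, the limit in the second equals $\int|\overline\Upsilon|^2d\mu$, and $|\overline\Upsilon|\ge|\Upsilon_0|/2$ on $\mathcal K$.

For the third, fix a particle $j$ of the subsystem and let $A=\{|p_j-w_j|\le L^{-1/4}\}$. In equilibrium, $V\neq0$ has probability $O(L^{-d})$. Conditionally on $V=0$, the velocities are uniform on a fixed sphere, so $\mu(A)\le CL^{-1/4}$. The evolving distribution gives $A$ probability one at all times. By Jensen's inequality, its relative entropy is at least $-\log\mu(A)$. ∎

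For hard disks, the limit in the second assertion is zero.

## *Conclusion.*

For an admissible potential, the reversible type of motion considered in [14] has positive probability, at least a power of the density, for every $N$ and every positive energy once the gas is sufficiently rarefied. The transfer of irreversibility from hard disks therefore fails over infinite times, however small the range is compared with the size of the torus.

The physical reason is that a smooth potential acts very weakly at its edge. The deflections in many grazing encounters then add up to a conservative restoring force. This force holds each particle in a layer where it never meets another at close range. The energy of relative motion of the subsystems is thus never converted into internal energy, apart from a small bounded exchange.

The result has three limits. The threshold $L_0$ depends on $N$, so the thermodynamic limit in a cube at fixed density is not covered. We give no upper bound on the total probability of reversible motion, and make no claim about the rest of the energy surface. Finally, hard walls and potentials vanishing to finite order at the edge lie outside the present argument.

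## References

[1] Bounemoura, A.: Positive measure of KAM tori for finitely differentiable Hamiltonians, *J. Éc. polytech. Math.* 7 (2020); arXiv:1812.03067.

[2] Deng, Y., Hani, Z. & Ma, X.: Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

[3] Deng, Y., Jiang, N. & Wu, Y.: Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.

[4] Donnay, V.J.: Elliptic islands in generalized Sinai billiards, *Ergodic Theory Dynam. Systems* 16 (1996), 975–1010.

[5] Donnay, V.J.: Non-ergodicity of two particles interacting via a smooth potential, *J. Stat. Phys.* 96 (1999), 1021–1048.

[6] Hardy, G.H.: *Orders of Infinity*, Cambridge University Press, 1910.

[7] Henrici, A. & Kappeler, T.: Nekhoroshev theorem for the periodic Toda lattice, *Chaos* 19 (2009); arXiv:0812.4912.

[8] Klages, R. et al.: Normal and anomalous diffusion in soft Lorentz gases, *Phys. Rev. Lett.* 122 (2019); arXiv:1811.06976.

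[9] Lindhard, J.: Influence of crystal lattice on motion of energetic charged particles, *Mat. Fys. Medd. Dan. Vid. Selsk.* 34, No. 14 (1965).

[10] Pöschel, J.: A lecture on the classical KAM theorem, *Proc. Sympos. Pure Math.* 69 (2001), 707–732.

[11] Rom-Kedar, V. & Turaev, D.: Stable motions of high energy particles interacting via a repelling potential, *Commun. Math. Phys.* 405 (2024); arXiv:2208.14993.

[12] Simányi, N.: Singularities and non-hyperbolic manifolds do not coincide, *Nonlinearity* 26 (2013), 1703–1717.

[13] Sinai, Ya.G.: Dynamical systems with elastic reflections, *Russian Math. Surveys* 25 (1970), 137–189.

[14] Somsikov, V.M.: The approach to the analysis of the dynamic of non-equilibrium open systems and irreversibility, arXiv preprint, November 2003.

[15] Turaev, D. & Rom-Kedar, V.: Elliptic islands appearing in near-ergodic flows, *Nonlinearity* 11 (1998), 575–600.
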